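# A mass inequality for relativistic stars, and nonlinear stability without symmetry in the absence of collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a radially stable static star in general relativity is a strict local minimizer of the ADM mass among maximal initial data with the same baryon number. No symmetry is assumed, and minimizing sequences converge to the star. It follows that every star before the first turning point of the mass is nonlinearly orbitally stable under the Einstein–Euler flow, for as long as the solution exists and does not collapse. Here "no collapse" means only that the inverse lapse and the isoperimetric constant stay below a fixed, arbitrarily large number. The same conclusion holds for isotropic polytropes and King models of the Einstein–Vlasov system.

## 1. Introduction and results

### 1.1 Previous results

The turning point principle of Zel'dovich and Wheeler predicts that static stars are stable up to the first maximum of the mass. The physical reason is that such a star should have the least mass among nearby configurations with its baryon number [HTWW]. The rigorous stability results so far concern the linearized equations in spherical symmetry.

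- Hadžić and Lin [HL] proved the radial linear turning point principle for gases, and Hao and Xu [HX] proved it for liquids.
- Fournodavlos and Schlue [FS] proved that the radial second variation of the mass is positive for small hard-phase stars.
- For the Einstein–Vlasov system, radial linear stability is known at small redshift, and instability at large redshift [HLR, R3]. Andréasson and Kunze [AK1, AK2] study a spherically symmetric variational problem and record that nonlinear stability is open even in spherical symmetry.

Without symmetry, the review [KR] notes that a rigorous proof of even linear stability of stars is lacking, and [R3] describes the Vlasov problem as out of reach. In Newtonian gravity nonlinear stability is known for galaxies [LMR] and, conditionally on the existence of solutions, for stars [R2, LWZ].

We prove the minimum principle and a conditional nonlinear stability theorem in general relativity, without symmetry and up to the turning point. To my knowledge both are new, and the second is new even in spherical symmetry.

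### 1.2 Stars

We set $G=c=1$. The equation of state $P\in C^1([\rho_s,\infty))$ has surface density $\rho_s\ge0$ and satisfies $P(\rho_s)=0$ and $0<P'\le1$ on $(\rho_s,\infty)$. We assume that
$$Q(\rho)=\int_{\rho_s}^\rho\frac{P'(t)}{t+P(t)}\,dt$$
is finite and unbounded, and that its inverse $g$ is $C^1$ on $[0,\infty)$. Put $P=Q=0$ on $[0,\rho_s]$, $g(y)=0$ for $y<0$, and $\Pi=P\circ g$. The baryon density is
$$\nu(\rho)=(\rho+P(\rho))e^{-Q(\rho)},\qquad \nu'=e^{-Q}.$$
Thus $\nu$ is an increasing concave bijection of $[0,\infty)$, with $\nu'\le1$ and $\nu(\rho)/\rho\to0$ as $\rho\to\infty$.

We speak of a *liquid* if $\rho_s>0$. This includes every equation of state in [HX]. We speak of a *gas* if $\rho_s=0$ and $g'(y)\sim c\,y^{n-1}$ as $y\downarrow0$, with $c>0$ and $1\le n<3$.

The star of central redshift $\kappa>0$ is the solution $(y_\kappa,m_\kappa)$ of
$$y'=-\frac{m+4\pi r^3\Pi(y)}{r(r-2m)},\qquad m'=4\pi r^2g(y),\qquad y(0)=\kappa,\quad m(0)=0.\tag{1}$$
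It has density $\rho_\kappa=g(y_\kappa)$, radius $R_\kappa$ (the zero of $y_\kappa$) and mass $M_\kappa$. Its enclosed and total baryon numbers are
$$b_\kappa(r)=\int_0^r\frac{4\pi t^2\nu(\rho_\kappa)}{\sqrt{1-2m_\kappa/t}}\,dt,\qquad N_\kappa=b_\kappa(R_\kappa).$$
In isotropic coordinates its spatial metric is $\gamma_\kappa=\psi_\kappa^4\gamma_E$, where $\gamma_E$ is Euclidean. We regard all profiles as functions on $\mathbb R^3$ through these coordinates.

A dot denotes $\partial_\kappa$ at fixed $r$, taken from the inside at the surface. We call $\kappa$ **radially stable** if $R_\kappa<\infty$ and Jacobi's condition holds:
$$\dot m_\kappa(r)>0\quad(0<r\le R_\kappa),\qquad \dot M_\kappa>0.\tag{2}$$
Let $(0,\kappa_*)$ be the largest initial interval on which $R_\kappa<\infty$ and $\dot M_\kappa>0$. Lemma 1 shows that, for liquids and gases, $\kappa_*>0$ and every $\kappa<\kappa_*$ is radially stable. Near a radially stable parameter, $\mathcal N(M_\kappa)=N_\kappa$ defines a $C^1$ function $\mathcal N$ with $\mathcal N'>0$ (Lemma 2).

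### 1.3 The mass inequality

Fix $p>3$ and $\frac12<\tau<1$. A **configuration** is a Riemannian metric $\gamma$ on $\mathbb R^3$ together with a measurable baryon density $D\ge0$, such that
$$\gamma-\gamma_E\in W^{2,p}_{-\tau},\qquad \varrho:=\frac{\mathrm{Scal}_\gamma}{16\pi}\in L^1,\qquad \varrho\ge\nu^{-1}(D).\tag{3}$$
The weighted spaces are those of [Ba]. All maximal Einstein–Euler data satisfy the last inequality (Section 6). We write $M$ for the ADM mass of $\gamma$ and $N=\int D\,dV_\gamma$.

Let $u$ solve $\Delta_\gamma u=2\pi\varrho u$ with $u\to1$ at infinity. Then $0<u\le1$. Set
$$\psi=1/u,\qquad\hat\gamma=u^4\gamma,\qquad\sigma=\psi^5\varrho .$$
The metric $\hat\gamma$ is scalar flat. Its mass $\hat M$ is nonnegative by the positive mass theorem, and
$$-\hat\Delta\psi=2\pi\sigma,\qquad M=\hat M+\int\sigma\,d\hat V.\tag{4}$$

The configuration is **$\Lambda$-bounded** if $\psi\le\Lambda$ and $\hat\gamma$ satisfies
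$$|\Omega|\le\Lambda|\partial\Omega|^{3/2}\quad\text{for all bounded sets }\Omega\text{ of finite perimeter}.\tag{5}$$
No uniform bound on densities or on derivatives of the metric is imposed.

Let $\sigma^*$ be the decreasing rearrangement of $\sigma$ with respect to $d\hat V$, a function on $(0,\infty)$. For the star, $\hat\gamma=\gamma_E$, and $\sigma_\kappa=\psi_\kappa^5\rho_\kappa$ is radially decreasing. Given $\kappa_0$, define
$$d(\gamma)=\hat M+\|\sigma^*-\sigma_{\kappa_0}^*\|_{L^1(0,\infty)}.$$
Then $|M-M_{\kappa_0}|\le d(\gamma)$.

The $L^1$ distance between rearrangements equals the $L^1$ distance between distribution functions. So $\sigma^*$ changes little if $\sigma$ changes little in $L^1$, or if the measure is multiplied by a function uniformly near 1. Hence $d$ is continuous in $(\gamma-\gamma_E,\varrho)\in W^{2,p}_{-\tau}\times L^1$.

To compare a configuration with the star we use the harmonic coordinates of $\hat\gamma$. These form a map $\Phi:\mathbb R^3\to\mathbb R^3$ with $\hat\Delta\Phi=0$ and $\Phi-x\in W^{2,p}_{1-\tau}$, unique up to translation [Ba]. The configuration is **$\varepsilon$-close** to the star $\kappa$ if, for some translation and some compact set $Z$:

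- outside $Z$, the map $\Phi$ is injective and $|\Phi^*\gamma_\kappa-\gamma|_\gamma\le\varepsilon$;
- $\int_Z(1+|d\Phi|^3)\,dV_\gamma\le\varepsilon$;
- $\int_{\mathbb R^3}\big(|\varrho-\rho_\kappa\circ\Phi|+|D-\nu(\rho_\kappa)\circ\Phi|\big)\,dV_\gamma\le\varepsilon$.

**Theorem A.** *Let $\kappa_0$ be radially stable and let $\Lambda\ge1$. There are $\delta_0,c>0$ such that the following hold for all $\Lambda$-bounded configurations with $d(\gamma)\le\delta_0$.*

*(i) We have*
$$\mathcal N(M)-N\ \ge\ c\Big(\hat M+\int\big(\varrho-\nu^{-1}(D)\big)\,dV_\gamma\Big)\ \ge\ 0.\tag{6}$$
*In particular, $N\ge N_{\kappa_0}$ implies $M\ge M_{\kappa_0}$.*

*(ii) If $N=\mathcal N(M)$, the configuration is isometric to the static star of mass $M$ on the branch through $\kappa_0$.*

*(iii) If a sequence of such configurations has $M_j\to M_{\kappa_0}$ and $N_j\to N_{\kappa_0}$, then $d(\gamma_j)\to0$, and the configurations are $\varepsilon_j$-close to the star $\kappa_0$ with $\varepsilon_j\to0$.*

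### 1.4 Nonlinear stability

For a **fluid**, let $W$ be its Lorentz factor relative to the slice and put $D=W\nu(\rho)$.

For **Vlasov matter**, let $\xi\in\mathbb R^3$ be the momentum in an orthonormal frame of the slice, and $\langle\xi\rangle=\sqrt{1+|\xi|^2}$. Let $\varphi$ be continuous, zero on $(-\infty,0]$ and strictly increasing on $[0,1]$. Assume $\varphi(t)\sim ct^k$ as $t\downarrow0$, with $0<k<3/2$. This covers polytropes and the King model $\varphi=(e^t-1)_+$. Put
$$f_y(\xi)=\varphi(1-e^{-y}\langle\xi\rangle),\qquad g(y)=\int\langle\xi\rangle f_y\,d\xi,\qquad \Pi(y)=\int\frac{|\xi|^2}{3\langle\xi\rangle}f_y\,d\xi .\tag{7}$$
These define a gas (Section 6). The static cluster $f_{y_\kappa(x)}(\xi)$ has the same metric as the corresponding star. For a general distribution function $f\ge0$ we put
$$D=\int\chi(f)\,d\xi,\qquad \chi(f)=\int_0^{\min(f,\varphi(1))}(1-\varphi^{-1}(t))\,dt,$$
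so that $N$ is a Casimir functional.

A solution on $[0,T)\times\mathbb R^3$, $T\le\infty$, with slices $(\gamma(t),K(t))$ is **admissible** if:

1. The slices are maximal, or the solution is spherically symmetric and $t$ is Schwarzschild time. The lapse $\alpha$ tends to 1 at infinity.
2. In suitable spatial coordinates, $(\gamma(t)-\gamma_E,\varrho(t))$ is continuous in $W^{2,p}_{-\tau}\times L^1$.
3. $M(t)\le M(0)$ and $N(t)\ge N(0)$.

Condition 3 holds with equality for classical isolated solutions. The solution is **$\Lambda$-noncollapsing** if $\alpha\ge1/\Lambda$ and every $\gamma(t)$ satisfies (5). In spherical symmetry we require only the bound on the lapse.

**Theorem B.** *Let $\kappa_0$ be radially stable, for example any $\kappa_0\in(0,\kappa_*)$ for a liquid, a gas or a cluster. For all $\Lambda\ge1$ and $\varepsilon>0$ there is $\delta>0$, independent of $T$, with the following property. Every admissible $\Lambda$-noncollapsing solution of the Einstein–Euler or Einstein–Vlasov system with*
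$$d(\gamma(0))+|N(0)-N_{\kappa_0}|\le\delta$$
*is $\varepsilon$-close to the static solution $\kappa_0$ for all $t\in[0,T)$. Moreover, at all such times, in the two cases respectively,*
$$\int\Big(|K|^2-(\operatorname{tr}K)^2+(\rho+P)(W^2-1)\Big)dV_\gamma\le C\big(\mathcal N(M(0))-N(0)\big),\tag{8}$$
$$\iint\langle\xi\rangle\,\big|f(t,x,\xi)-f_{y_{\kappa_0}(\Phi(x))}(\xi)\big|\,d\xi\,dV_\gamma\le\varepsilon.\tag{9}$$

**Scope.** Theorem B is an a priori estimate, like its Newtonian analogue [R2]. It does not prove global existence, decay, or the absence of collapse. For liquids the threshold is sharp: a growing mode appears just beyond $\kappa_*$ if this critical point is nondegenerate [HX]. We do not claim that the threshold is sharp for Vlasov matter.

The bound on $\psi$ cannot be dropped from Theorem A, for a reason that goes back to Zel'dovich (see [HTWW]). Take $\hat\gamma=\gamma_E$, $\sigma=\sigma_{\kappa_0}+\varepsilon|B_\ell|^{-1}1_{B_\ell}$ and $D=\nu(\varrho)$. Then $d=\varepsilon$ and $M=M_{\kappa_0}+\varepsilon$. On $B_\ell$ we have $\psi\ge\varepsilon/(2\ell)$ and $\varrho=O(\ell^2)$. Hence $N\ge\varepsilon^2/(4\ell)\to\infty$ as $\ell\to0$.

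**Method.** We apply Talenti's symmetrization [T] to (4), comparing $\hat\gamma$ with a Schwarzschild metric through an isoperimetric inequality of Jauregui and Lee [JL]. The nonspherical gravitational field then becomes a central mass that carries no baryons. The spherical problem is solved by a Weierstrass field made of the static stars themselves.

## 2. The static stars form a field of extremals

Temporarily extend $g$ and $\Pi$ from $[0,\infty)$ to $C^1$ functions on $\mathbb R$. The usual contraction argument for (1) shows that $y_\kappa$ and $m_\kappa/r^3$ are $C^1$ in $\kappa$, uniformly on $[0,R_\kappa]$ (compare [HX, §2]). Since $y'(R)<0$, finite radius is an open condition and $R_\kappa$ is $C^1$. Inside the star, $(\dot y,\dot m)$ solves a homogeneous linear system, and
$$\dot m'=4\pi r^2g'(y)\dot y,\qquad \dot R=-\frac{\dot y(R)}{y'(R)},\qquad \dot M=\dot m(R)+4\pi R^2\rho_s\dot R.\tag{10}$$
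Also $\dot m/r^3\to\frac{4\pi}3g'(\kappa)>0$ as $r\to0$. Hence (2) is an open condition.

**Lemma 1.** *For a liquid or a gas, $\kappa_*>0$ and every $\kappa\in(0,\kappa_*)$ is radially stable.*

*Proof.* Set $n=0$ for a liquid. Rescale $y=\epsilon Y$, $r=\epsilon^{(1-n)/2}x$ and $m=\epsilon^{(3-n)/2}\mathfrak m$. As $\epsilon\to0$, we have $\epsilon^{-n}g(\epsilon Y)\to c_0Y^n$ with $c_0>0$, and $\epsilon^{-n}\Pi(\epsilon Y)\to0$, both in $C^1([0,2])$. So the solutions of (1), and their derivatives in $a=Y(0)$, converge to those of the Lane–Emden system
$$Y'=-\mathfrak m/x^2,\qquad \mathfrak m'=4\pi c_0x^2Y^n,$$
whose solutions have finite radius.

If $n=0$, then $\partial_aY=1$. So $\dot y>0$ for small $\kappa$, and (10) gives (2). If $1\le n<3$, scaling gives, at $a=1$,
$$\partial_a\mathfrak m=\tfrac{3-n}2\mathfrak m+\tfrac{n-1}2x\mathfrak m'\ge cx^3$$
inside the star. Again (2) holds for small $\kappa$.

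It remains to show that (2) is a closed condition in $(0,\kappa_*)$. At a limit parameter, $\dot m\ge0$. An interior zero of $\dot m$ would be a double zero, so $\dot y$ would vanish there too. This forces $(\dot y,\dot m)\equiv0$, whereas $\dot y(0)=1$. If $\dot m(R)=0$, then (10) gives in turn $\dot y(R)\le0$, $\dot R\le0$ and $\dot M\le0$, a contradiction. ∎

Fix an interval $J=[\kappa_-,\kappa_+]$ of radially stable parameters with $\kappa_0$ in its interior. For fixed $r$, the function $\kappa\mapsto m_\kappa(r)$ is Lipschitz. Almost everywhere its derivative is either the interior derivative or $\dot M_\kappa$. Therefore
$$c\min(r^3,1)\le\partial_\kappa m_\kappa(r)\le C\min(r^3,1).\tag{11}$$
So the graphs of the $m_\kappa$ foliate the region
$$\mathcal R=\{(r,m):r>0,\ m_{\kappa_-}(r)\le m\le m_{\kappa_+}(r)\},$$
and the label $\kappa(r,m)$ is locally Lipschitz. On $\mathcal R$ we have
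$$1-2m/r\ge c,\qquad 2m/r\le C\min(r^2,r^{-1}).\tag{12}$$
Define $y(r,m)=y_{\kappa(r,m)}(r)$ and $S(r,m)=b_{\kappa(r,m)}(r)$.

**Lemma 2.** *The function $S$ is $C^1$. With $w=\sqrt{1-2m/r}$,*
$$dS=\frac{e^{-y}}{w}\big(dm+4\pi r^2\Pi(y)\,dr\big).\tag{13}$$
*Outside the stars, $S=\mathcal N(m)$.*

*Proof.* Equation (1) gives $(e^{-y}/w)'=4\pi r\,\nu(\rho_\kappa)w^{-3}$. Inside the star it follows that
$$\dot b'=\frac{e^{-y}}w\dot m'+\frac{4\pi r\,\nu(\rho_\kappa)}{w^3}\dot m=\Big(\frac{e^{-y}}w\dot m\Big)'.$$
Thus $\dot b=e^{-y}w^{-1}\dot m$. By (10) and $\nu(\rho_s)=\rho_s$, we get $\dot N=\dot M/w(R)$. Outside the star, $e^{-y}/w$ is constant in $r$. So $S_m=e^{-y}/w$ on both sides of the surface.

Differentiating $S(r,m_\kappa(r))=b_\kappa(r)$ in $r$ gives the formula for $S_r$, because $\nu(g)=e^{-y}(g+\Pi)$. Thus the locally Lipschitz function $S$ satisfies (13) off the null set $\{(R_\kappa,M_\kappa)\}$. The coefficients in (13) are continuous, so $S$ is $C^1$. ∎

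The Weierstrass excess function of this field is
$$X(\rho,y)=e^{-y}(\rho+\Pi(y))-\nu(\rho).$$
For $y\ge0$ it is the gap between $\nu$ and its tangent line at $g(y)$. The properties of $\nu$ give the following.

- **(X1)** $X\ge0$. For $y\ne0$ it vanishes only at $\rho=g(y)$. For $y=0$ it vanishes only for $\rho\le\rho_s$.
- **(X2)** $X\ge c\rho$ if $y\le\kappa_+$ and $\rho$ is large. Also $X\ge(e^{-y}-1)\rho$ if $y<0$.
- **(X3)** For $y$ in a compact subset of $(0,\infty)$, $X\ge c\min(z^2,|z|)$, where $z=\rho-g(y)$.

The last property holds because $X$ is convex in $\rho$ and $\nu''<0$ on $(\rho_s,\infty)$.

## 3. Symmetrization

We use two results from the literature.

**Jauregui–Lee** [JL, final theorem of §4]. Consider a smooth asymptotically flat 3-manifold of mass 1 with nonnegative scalar curvature, empty or minimal boundary, and no compact minimal surface in its interior. Let $\Omega$ be an outward-minimizing region enclosing that boundary, with $\partial\Omega$ of class $C^{1,1}$ and disjoint from it. Suppose its area $A$ and volume $V$ satisfy $A\ge36\pi$ and $A^{3/2}\le6\sqrt\pi\,V$. Then
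$$V\le\frac{A^{3/2}}{6\sqrt\pi}+\frac A2+C\sqrt A,$$
where $C$ depends only on the constant in the isoperimetric inequality.

**Bray–Kazaras–Khuri–Stern** [BKKS, Theorem 1.2]. On a smooth asymptotically flat $\mathbb R^3$ with nonnegative scalar curvature and mass $\hat M$, each harmonic coordinate satisfies
$$\int|\nabla^2\Phi^a|^2/|\nabla\Phi^a|\le16\pi\hat M.$$
They treat $\mathbb R^3$ minus finitely many balls with minimal boundary. We use the case with no balls removed.

**Lemma 3.** *For a $\Lambda$-bounded configuration, the metric $\hat\gamma$ has the following properties.*

*(a) For each $\eta>0$ there is $C_\eta=C(\eta,\Lambda)$ such that every bounded set with $|\partial\Omega|=4\pi a^2$ satisfies*
$$|\Omega|\le\tfrac{4\pi}3a^3+2\pi(1+\eta)\hat Ma^2+C_\eta\hat M^3.$$

*(b) $\displaystyle\int\frac{|\nabla d\Phi|^2}{1+|d\Phi|}\,d\hat V\le48\pi\hat M$.*

*Proof.* We first reduce to smooth metrics. Approximate $\hat\gamma$ in $W^{2,p}_{-\tau}$ by smooth metrics that are Euclidean near infinity. The conformal Laplacian is invertible near $\hat\gamma$, so conformal factors tending to 1 make these metrics scalar flat. Their masses converge to $\hat M$, and their harmonic coordinates converge in $W^{2,p}_{\rm loc}$ [Ba]. They eventually satisfy (5) with constant $2\Lambda$. Both claims pass to the limit.

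Now (b) follows from [BKKS]. In (a), the case $\hat M=0$ is Euclidean. Otherwise scale so that $\hat M=1$. Let $H$ be the compact region, possibly empty, enclosed by the outermost minimal surfaces. The Penrose inequality [Br] gives $|\partial H|\le16\pi$, so $|H|\le C$ by (5).

Approximate $\Omega$ by a smooth set, adjoin a thin neighbourhood of $H$, smooth the result, and take its minimizing hull [HI]. We obtain an outward-minimizing $C^{1,1}$ region with area $A\le4\pi a^2+C$ and with volume $V\ge|\Omega|-C$ outside $H$.

If $A<36\pi$, then $V\le C$. If $A^{3/2}>6\sqrt\pi V$, the Euclidean bound holds. In the remaining case [JL] applies. In all cases
$$|\Omega|\le\tfrac{4\pi}3a^3+2\pi a^2+C(a+1),$$
which implies (a). ∎

Fix $\eta>0$ so small that $\eta\max\mathcal N'\le\frac12e^{-\kappa_+}$, where the maximum is over $[M_{\kappa_-},M_{\kappa_+}]$. From now on constants depend only on the equation of state, $\kappa_0$, $J$ and $\Lambda$. Put
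$$\mu=(1+\eta)\hat M,\qquad s_0=C_\eta\hat M^3+60\mu^3.$$
Define $a(s)$ for $s\ge s_0$ by
$$s=s_0+\int_{2\mu}^{a(s)}\frac{4\pi t^2}{\sqrt{1-2\mu/t}}\,dt.\tag{14}$$
The integrand is at least $4\pi t^2+4\pi\mu t$, so $s\ge\frac{4\pi}3a^3+2\pi\mu a^2+C_\eta\hat M^3$. By Lemma 3(a), every bounded set of volume $s\ge s_0$ has perimeter at least $4\pi a(s)^2$.

Define
$$q(s)=\int_0^s\sigma^*,\qquad v(s)=1+\int_s^\infty\frac{q}{8\pi a^4}\quad(s>s_0),\qquad F(\sigma,\psi)=\psi^6\nu(\sigma\psi^{-5}),$$
and let $\psi^*=1+(\psi-1)^*$.

**Lemma 4.** *The function $F$ is strictly increasing in $\psi$ when $\sigma>0$, and*
$$\int\nu(\varrho)\,dV_\gamma\le\int_0^\infty F(\sigma^*,\psi^*)\,ds.\tag{15}$$
*Moreover,*
$$\psi^*(s)\le v(s)\quad(s>s_0),\qquad \psi^*(s)\le\psi^*(s')+Cq(s')s^{-1/3}\quad(0<s<s').\tag{16}$$

*Proof.* We have $F(\sigma,\psi)=\int_0^\sigma\psi\,\nu'(t\psi^{-5})\,dt$, and the integrand is strictly increasing in $\psi$. The left side of (15) equals $\int F(\sigma,\psi)\,d\hat V$. Applying the Hardy–Littlewood inequality on each set $\{\sigma>t\}$ gives (15).

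For (16) we follow Talenti. Let $V(t)=|\{\psi>t\}|$. The coarea formula, Cauchy–Schwarz and (4) give, for almost every $t>1$,
$$|\partial\{\psi>t\}|^2\le-V'(t)\,2\pi\int_{\{\psi>t\}}\sigma\,d\hat V\le-2\pi V'(t)\,q(V(t)).$$
If sets of volume $s$ have perimeter at least $I(s)$, integration yields $\psi^*(s)-\psi^*(s')\le2\pi\int_s^{s'}q/I^2$. Take first $I=4\pi a^2$ and $s'=\infty$, and then $I=(s/\Lambda)^{2/3}$. ∎

Multiply the Schwarzschild metric of mass $\mu$, with area radius $a$, by $v^4$. This gives a spherical comparison metric. Its area radius $r$, radial derivative $w$, Hawking mass $m$ and density $\rho^\sharp$ are
$$r=v^2a,\qquad w=\sqrt{1-\frac{2\mu}a}-\frac q{va},\qquad \rho^\sharp=\sigma^*v^{-5},$$
$$m=\frac r2(1-w^2)=v^2\mu+vq\sqrt{1-\frac{2\mu}a}-\frac{q^2}{2a}.\tag{17}$$
Direct differentiation gives
$$\frac{dr}{ds}=\frac{wv^6}{4\pi r^2},\qquad\frac{dm}{ds}=wv^6\rho^\sharp.\tag{18}$$
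As $s\to\infty$, we have $w\to1$ and $m\to M+\eta\hat M$. Applied to a star, this construction returns that star.

## 4. Proof of Theorem A(i)

In this section $o(1)$ tends to zero as $d(\gamma)\to0$, uniformly over $\Lambda$-bounded configurations.

**Step 1: the exterior.** Let $s_1\ge s_0$ be the least number such that $(r(s),m(s))$ lies in the interior of $\mathcal R$ for all $s>s_1$.

Fix $s'>0$. As $d\to0$, the functions $q$, $v$, $m$ and $\log r$ converge uniformly on $[s',\infty)$ to those of the star $\kappa_0$. By (11), the label $\kappa(r(s),m(s))$ converges uniformly to $\kappa_0$ there. Hence $s_1=o(1)$.

On $(s_1,\infty)$ we have $w\ge c$, by (12) and continuity. So $r$ is increasing there, and its infimum $r_1$ is $o(1)$. Furthermore,
$$0\le-\frac{d\log v^2}{d\log r}=\frac q{vaw}\le\frac{1-w}w\le C\min(r^2,r^{-1}).$$
Therefore $1\le v\le C$ on $(s_1,\infty)$.

Let $S_1\ge0$ be the limit of $S(r(s),m(s))$ as $s\downarrow s_1$. By (13) and (18), $dS/ds=e^{-y}(\rho^\sharp+\Pi(y))v^6$. Together with (16) this gives
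$$\int_{s_1}^\infty F(\sigma^*,\psi^*)\,ds\le\mathcal N(M+\eta\hat M)-S_1-\int_{s_1}^\infty X(\rho^\sharp,y)v^6\,ds.\tag{19}$$

In Steps 2–4 we assume $s_1>0$. Otherwise $\hat M=0$, and (19) already gives (24) below.

**Step 2: the size of the core.** If $\hat M>0$, then $w(s_0)\le0$. So in every case $s_1>s_0$, and the curve reaches $\partial\mathcal R$ at $s_1$. A subscript 1 denotes values there. Thus $\kappa_1\in\{\kappa_-,\kappa_+\}$.

By (12), $1-w_1=O(r_1^2)$. Since $1-w\ge\mu/a+q/(va)$ and $a_1\le r_1\le Ca_1$, we obtain $\mu+q_1=O(a_1^3)$. Now (14) gives $s_1=\frac{4\pi}3a_1^3(1+o(1))$. Consequently
$$q_1=O(s_1),\qquad \tfrac{4\pi}3r_1^3=v_1^6s_1(1+o(1)).$$
Use (17) and expand $m_{\kappa_1}$ and $b_{\kappa_1}$ at the centre. With $\rho_1:=g(\kappa_1)$, we get
$$v_1^2\mu+v_1q_1=\rho_1v_1^6s_1+o(s_1),\qquad S_1=\nu(\rho_1)v_1^6s_1+o(s_1).\tag{20}$$

**Step 3: the baryons in the core.** On $(0,s_1^2)$, the bounds $1\le\psi^*\le\Lambda$ and Jensen's inequality give
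$$\int_0^{s_1^2}F(\sigma^*,\psi^*)\,ds\le\Lambda^6s_1^2\,\nu(C/s_1)=o(s_1).$$
On $(s_1^2,s_1)$, (16) gives $\psi^*\le v_1+Cs_1^{1/3}$. We also have $F(\sigma,\psi)\le\sigma\psi$, and $F(\sigma,t\psi)\le t^6F(\sigma,\psi)$ for $t\ge1$. Hence
$$\int_0^{s_1}F(\sigma^*,\psi^*)\,ds\le\int_0^{s_1}F(\sigma^*,v_1)\,ds+o(s_1).$$

On $(0,s_1)$ we now redefine $v=v_1$, $y=\kappa_1$ and $\rho^\sharp=\sigma^*v_1^{-5}$. By the definition of $X$,
$$\int_0^{s_1}F(\sigma^*,v_1)\,ds=e^{-\kappa_1}\big(v_1q_1+\Pi(\kappa_1)v_1^6s_1\big)-\int_0^{s_1}Xv^6\,ds.$$
Insert (20) and use $\nu(\rho_1)=e^{-\kappa_1}(\rho_1+\Pi(\kappa_1))$. Since $v_1^2\mu\ge\hat M$, we obtain
$$\int_0^{s_1}F(\sigma^*,\psi^*)\,ds\le S_1-e^{-\kappa_+}\hat M-\int_0^{s_1}Xv^6\,ds+o(s_1).\tag{21}$$

**Step 4: the cost of reaching $\partial\mathcal R$.** Let $\mathcal X=\int_0^\infty X(\rho^\sharp,y)v^6\,ds$. We claim that
$$\mathcal X\ge cs_1.\tag{22}$$

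Let $r_2=\frac12\min_JR_\kappa$, and use $r\in[r_1,r_2]$ as the parameter along the curve. Put $z=\rho^\sharp-g(y)$. Differentiating $m=m_{\kappa(r)}(r)$ and using (18) gives
$$\dot m_\kappa\,\frac{d\kappa}{dr}=4\pi r^2z.\tag{23}$$
So $|d\kappa/dr|\le C|z|/r$ by (11). Since $\kappa(r_2)=\kappa_0+o(1)$ and $\kappa(r_1)=\kappa_\pm$, there is a fixed $c_1\in(0,1]$ with $\int_{r_1}^{r_2}|z|\,dr/r\ge c_1$.

For $0<t\le1$ we have $|z|\le t+t^{-1}\min(z^2,|z|)$. Choose $t=c_1(r_1/r)^3$. By (X3) and $v^6ds\ge4\pi r^2dr$,
$$c_1\le\frac{c_1}3+\frac1{c_1r_1^3}\int_{r_1}^{r_2}\min(z^2,|z|)\,r^2dr\le\frac{c_1}3+\frac{C\mathcal X}{r_1^3}.$$
This proves (22).

**Step 5: conclusion.** Add (19) and (21). For $\delta_0$ small, (22) absorbs the error $o(s_1)$. By (15) and the choice of $\eta$,
$$\int\nu(\varrho)\,dV_\gamma\le\mathcal N(M)-\tfrac12e^{-\kappa_+}\hat M-\tfrac12\mathcal X.\tag{24}$$
Therefore
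$$\mathcal N(M)-N\ge c(\hat M+\mathcal X)+\int(\nu(\varrho)-D)\,dV_\gamma.\tag{25}$$

By (X2) and $1\le v\le C$, there is a fixed $L>\max_{\kappa\in J}\|\sigma_\kappa\|_\infty$ such that
$$\int_{\{\sigma>L\}}\sigma\,d\hat V=\int_{\{\sigma^*>L\}}\sigma^*\,ds\le C\mathcal X.\tag{26}$$
Where $\sigma>L$, use $\varrho\,dV_\gamma\le\Lambda\sigma\,d\hat V$. Where $\sigma\le L$, we have $\varrho\le L$, and so $\varrho-\nu^{-1}(D)\le(\nu(\varrho)-D)/\nu'(L)$. Thus (25) and (26) imply (6). ∎

## 5. Proof of Theorem A(ii) and (iii)

Consider $\Lambda$-bounded configurations with $d(\gamma_j)\le\delta_0$, $M_j\to M_\kappa$ for some $\kappa\in J$, and $\mathcal N(M_j)-N_j\to0$. By (25) and (22), the quantities $\hat M_j$, $\mathcal X_j$ and $s_{1,j}$ tend to zero. We show that the configurations converge to the star $\kappa$. It suffices to do so along a subsequence of any given subsequence.

**Step 1: $\sigma_j^*\to\sigma_\kappa^*$ in $L^1$.** By Helly's theorem we may assume $\sigma_j^*\to\bar\sigma$ almost everywhere. For $s$ larger than a fixed $s_2$ we have $r\ge2\max_JR_\kappa$, and so $y\le-c$. Then (X2) gives $\int_{s_2}^\infty\sigma_j^*\le C\mathcal X_j\to0$. With (26), this shows that $\sigma_j^*\to\bar\sigma$ in $L^1$ and that $\bar\sigma\le L$.

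The comparison functions therefore converge, locally uniformly on $(0,\infty)$, to those built from $\bar\sigma$ with $\mu=s_0=0$. The limit curve lies in $\mathcal R$ and is a locally Lipschitz graph over $r\in(0,\infty)$. By Fatou's lemma, $X(\rho^\sharp,y)=0$ almost everywhere along it.

Let $\bar\kappa(r)$ be the label along this curve. On $\{y\ne0\}$, (X1) and (23) give $\bar\kappa'=0$ almost everywhere.

On $\{y=0\}$ we have $r=R_{\bar\kappa(r)}$ and $m=M_{\bar\kappa(r)}$. Differentiating these identities at almost every point of that set gives
$$\dot M-4\pi R^2\rho^\sharp\dot R=0,\qquad 0\le\rho^\sharp\le\rho_s.$$
The left side is affine in $\rho^\sharp$. By (2) and (10), it is positive at both $\rho^\sharp=0$ and $\rho^\sharp=\rho_s$. So $\{y=0\}$ is a null set.

Hence $\bar\kappa$ is constant, and the total mass shows that $\bar\kappa=\kappa$. The limit comparison metric is the star, so $\bar\sigma=\sigma_\kappa^*$ and $v_j\to\psi_\kappa^*$.

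**Step 2: $\psi_j$ nearly attains the central value of the star.** We may assume $\psi_j^*\to\bar\psi$ almost everywhere. By (16), $\bar\psi\le\psi_\kappa^*$. Passing to the limit in (15) gives
$$\int F(\sigma_\kappa^*,\psi_\kappa^*)=N_\kappa\le\int F(\sigma_\kappa^*,\bar\psi).$$
Strict monotonicity of $F$ yields $\bar\psi=\psi_\kappa^*$ almost everywhere on $\{\sigma_\kappa^*>0\}$. Hence
$$\liminf_j|\{\psi_j>t\}|>0\qquad\text{for every }t<\psi_\kappa(0).\tag{27}$$

**Step 3: the harmonic coordinates are nearly isometric.** The use of [BKKS] for this purpose comes from work on stability of the positive mass theorem, such as [DS]. We often drop the index $j$. Norms and volumes in the domain refer to $\hat\gamma$.

Let $h$ be the distance from $d\Phi$ to the set of orientation-preserving linear isometries into $\mathbb R^3$. Parallel transport preserves this set, so $|\nabla h|\le|\nabla d\Phi|$. Also $h\to0$ at infinity. Lemma 3(b) and the Sobolev inequality implied by (5) give
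$$\int|\nabla\sqrt{1+h}|^2\le C\hat M,\qquad\int(\sqrt{1+h}-1)^6\le C\hat M^3.\tag{28}$$
Let $\epsilon_j=\hat M_j^{1/4}+1/j$. The compact set $\Gamma=\{h\ge\epsilon_j\}$ satisfies
$$\int_\Gamma(1+|d\Phi|^3)\le C\epsilon_j^{-6}\hat M_j^3\to0.$$

The map $\Phi$ is proper and has degree one. Put $Y=\Phi(\Gamma)$ and $Z=\Phi^{-1}(Y)$. The area formula gives $|Y|\to0$, and the degree formula gives
$$|Y|=\int_Z\det d\Phi\ge\tfrac12|Z\setminus\Gamma|-\int_\Gamma|\det d\Phi|.$$
Hence
$$\int_Z(1+|d\Phi|^3)\to0.\tag{29}$$
Each point outside $Y$ has only positively oriented regular preimages, so it has exactly one. Thus $\Phi:\mathbb R^3\setminus Z\to\mathbb R^3\setminus Y$ is a diffeomorphism with $|\Phi^*\gamma_E-\hat\gamma|\le C\epsilon_j$.

**Step 4: comparison with a Euclidean potential.** Define $\tilde\sigma=\min(\sigma,L)\circ\Phi^{-1}$ outside $Y$, and $\tilde\sigma=0$ on $Y$. By Step 1 and (29),
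$$\int|\sigma-\tilde\sigma\circ\Phi|\,d\hat V\to0.$$
Consequently the Euclidean symmetric decreasing rearrangement $\tilde\sigma^\circ$ converges to $\sigma_\kappa$ in $L^1$.

Let $U=\frac1{2|x|}*\tilde\sigma$ and $\omega=\psi-1$. We claim that
$$\omega-U\circ\Phi\to0\quad\text{in measure}.\tag{30}$$
By (4), $\int|\nabla\omega|^2=2\pi\int\sigma\omega\le C$, and so $\|\omega\|_6\le C$. Put
$$\zeta=\min\big(1,(2-4h)_+\big),\qquad\tilde\omega(x)=\sum_{x'\in\Phi^{-1}(x)}(\zeta\omega)(x').$$
On the support of $\zeta$, the proper map $\Phi$ is a local diffeomorphism with singular values in $[\frac12,\frac32]$. So the sum is locally finite and $\tilde\omega\in W^{1,1}_{\rm loc}$. Outside $Y$ it equals $\omega\circ\Phi^{-1}$. By (28), $\|\nabla(\zeta\omega)\|_2\le C$. The area formula now gives
$$\|\nabla\tilde\omega\|_{L^2(\mathbb R^3\setminus Y)}\le C,\qquad\int_Y(\tilde\omega+|\nabla\tilde\omega|)\,dx\to0.\tag{31}$$

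Fix a radial mollifier $\theta$ at scale $\ell$ and a point $x_0$. Let $G=\frac1{2|x|}*\theta(\cdot-x_0)$. Then $G$ is bounded and $\nabla^2G\in L^\infty\cap L^{6/5}$, with norms independent of $x_0$. Since $\Phi$ is harmonic, Green's identity reads
$$2\pi\int\sigma\,(G\circ\Phi)\,d\hat V=-\int\omega\,(\partial_{ab}G\circ\Phi)\,\langle\nabla\Phi^a,\nabla\Phi^b\rangle\,d\hat V.$$
There are no boundary terms, because on spheres of large radius they are $O(|x|^{-\tau})$.

The contribution of $Z$ tends to zero by (29). Outside $Z$, replacing $\hat\gamma$ by $\Phi^*\gamma_E$ changes the right side by at most $C\epsilon_j\|\omega\|_6\|\nabla^2G\|_{6/5}$. Since $-\Delta G=2\pi\theta(\cdot-x_0)$, we conclude that $\theta*(U-\tilde\omega)\to0$ uniformly.

The functions $U$ are uniformly Lipschitz, so $|U-\theta*U|\le C\ell$. By (31), $|\tilde\omega-\theta*\tilde\omega|$ is bounded by a function of $L^2$ norm at most $C\ell$ plus a function whose $L^1$ norm tends to zero. Letting $j\to\infty$ and then $\ell\to0$ proves (30).

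**Step 5: the matter is round.** By (27) and (30), $\liminf\max U\ge\psi_\kappa(0)-1$. Translate $\Phi$ so that $U$ is maximal at the origin. Since
$$\int\frac{\tilde\sigma^\circ}{2|x|}\,dx\to\int\frac{\sigma_\kappa}{2|x|}\,dx=\psi_\kappa(0)-1,$$
the nonnegative quantity $\int(\tilde\sigma^\circ-\tilde\sigma)|x|^{-1}dx$ tends to zero.

Let $E_t=\{\tilde\sigma>t\}$, and let $B_t$ be the centred ball of the same volume, with radius $r_t$. At least half of $B_t\setminus E_t$ lies at distance at least $|B_t\setminus E_t|/(8\pi r_t^2)$ from $\partial B_t$. Therefore
$$\int_{B_t}\frac{dx}{|x|}-\int_{E_t}\frac{dx}{|x|}\ge\int_{B_t\setminus E_t}\Big(\frac1{|x|}-\frac1{r_t}\Big)dx\ge\frac{|B_t\setminus E_t|^2}{16\pi r_t^4}.$$
For $t\ge t_0>0$ the radii $r_t$ are bounded. Integrating in $t$ gives $\int_{t_0}^L|B_t\triangle E_t|\,dt\to0$. The levels below $t_0$ contribute at most $2\int\min(\tilde\sigma^\circ,t_0)\le Ct_0+o(1)$. Hence $\tilde\sigma\to\sigma_\kappa$ in $L^1$.

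Since $\tilde\sigma\le L$, it follows that $U\to\psi_\kappa-1$ uniformly. By (30), $\psi-\psi_\kappa\circ\Phi\to0$ in measure. Add to $Z$ the compact set $\{|\psi-\psi_\kappa\circ\Phi|\ge\epsilon_j'\}$, where $\epsilon_j'\to0$ slowly enough that (29) persists.

Outside $Z$ we now have $|\Phi^*\gamma_\kappa-\gamma|_\gamma\to0$ uniformly. Since $\varrho=\sigma\psi^{-5}$ and $1\le\psi\le\Lambda$, we also have $\int|\varrho-\rho_\kappa\circ\Phi|\,dV_\gamma\to0$. The corresponding statement for $D$ follows from (25) and $\nu'\le1$. So the configurations are $\varepsilon_j$-close to the star $\kappa$, with $\varepsilon_j\to0$.

Taking $\kappa=\kappa_0$ proves (iii). For (ii), use a constant sequence. Then $\hat M=0$, the map $\Phi$ is an isometry from $\hat\gamma$ to $\gamma_E$, and Step 5 gives $\sigma=\sigma_\kappa\circ\Phi$. Hence $\gamma=\Phi^*\gamma_\kappa$, and $D=\nu(\varrho)$ by (25). ∎

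## 6. Proof of Theorem B

Let $E$ be the energy density seen by the normal observers. The Hamiltonian constraint is
$$16\pi\varrho=16\pi E+|K|^2-(\operatorname{tr}K)^2.$$
On a maximal slice $\operatorname{tr}K=0$. On a slice of Schwarzschild time, $K$ has rank at most one. In both cases $|K|^2\ge(\operatorname{tr}K)^2$, so $\varrho\ge E$.

**Fluid slices are configurations.** Here $E=\rho+(\rho+P)(W^2-1)$. For fixed $\rho$, let $\rho_W=\nu^{-1}(W\nu(\rho))$. Then $W\partial_W\rho_W=\rho_W+P(\rho_W)$. Since $P'\le1$, this gives $\rho_W+P(\rho_W)\le W^2(\rho+P(\rho))$. Integrating in $W$ yields
$$\nu^{-1}(D)=\rho_W\le\rho+\tfrac12(\rho+P)(W^2-1).$$
Therefore
$$\varrho-\nu^{-1}(D)\ge\frac{|K|^2-(\operatorname{tr}K)^2}{16\pi}+\frac12(\rho+P)(W^2-1)\ge0.\tag{32}$$

**Vlasov slices are configurations.** For $y>0$, the substitution $\langle\xi\rangle=e^yt$ in (7) gives
$$g=4\pi e^{4y}\int_{e^{-y}}^1\varphi(1-t)\,t^2(t^2-e^{-2y})^{1/2}dt,\qquad \Pi=\frac{4\pi}3e^{4y}\int_{e^{-y}}^1\varphi(1-t)(t^2-e^{-2y})^{3/2}dt.$$
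Differentiation shows that $\Pi'=g+\Pi\le\frac43g$, that $g'\ge4g$, and that $g'\sim c\,y^{k+1/2}$ as $y\downarrow0$. So $P=\Pi\circ g^{-1}$ is the equation of state of a gas, with $Q=g^{-1}$, $0<P'\le\frac13$ and $n=k+\frac32$.

For $\lambda>0$, the concave function $\chi(f)-\lambda f$ attains its maximum $\int_0^{1-\lambda}\varphi$ at $f=\varphi(1-\lambda)$. Hence
$$\beta_y(f):=\chi(f_y)-\chi(f)+e^{-y}\langle\xi\rangle(f-f_y)\ge0.$$
An integration by parts in $|\xi|$ gives $\int(\chi(f_y)-e^{-y}\langle\xi\rangle f_y)\,d\xi=e^{-y}\Pi(y)$. Since $E=\int\langle\xi\rangle f\,d\xi$, we obtain
$$0\le\int\beta_y(f)\,d\xi=e^{-y}(E+\Pi(y))-D.\tag{33}$$
Choosing $y=Q(E)$ gives $D\le\nu(E)\le\nu(\varrho)$, with equality for the static cluster. This step adapts Rein's reduction from kinetic to fluid functionals [R1]. See [HLR] for a linear relativistic version.

**The slices are $\Lambda^7$-bounded.** For a maximal foliation the lapse satisfies
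$$\Delta\alpha=\alpha\big(|K|^2+4\pi(E+\operatorname{tr}\mathsf S)\big)\ge2\pi\varrho\,\alpha,$$
because the spatial stress $\mathsf S$ has nonnegative trace. The maximum principle gives $\alpha\le u$, so $\psi\le\Lambda$.

In Schwarzschild coordinates, with $w=\sqrt{1-2m/r}$, the radial pressure is nonnegative, and so
$$(\log\alpha)'\ge\frac{w^{-2}-1}{2r}\ge\frac{w^{-1}-1}r=-(\log\psi^2)'.$$
Integrating from infinity gives $\psi^2\le1/\alpha\le\Lambda$.

Since $1\le\psi\le\Lambda$, inequality (5) for $\gamma$ implies (5) for $\hat\gamma$ with constant $\Lambda^7$. In spherical symmetry $\hat\gamma$ is flat, so (5) is automatic.

**The continuity argument.** Take $\delta_0$ from Theorem A with constant $\Lambda^7$, and let $\delta<\delta_0$. As long as $d(\gamma(t))\le\delta_0$, part (i) gives
$$N_{\kappa_0}-\delta\le N(0)\le N(t)\le\mathcal N(M(t))\le\mathcal N(M(0))\le\mathcal N(M_{\kappa_0}+\delta).$$
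So $M(t)$ and $N(t)$ are within $C\delta$ of $M_{\kappa_0}$ and $N_{\kappa_0}$.

By part (iii), if $\delta$ is small enough, every such slice is $\varepsilon$-close to the star and has $d(\gamma(t))\le\delta_0/2$. Since $d(\gamma(t))$ is continuous, it never reaches $\delta_0$. This proves closeness for all $t<T$. Estimate (8) follows from (6) and (32).

**The distribution function.** To prove (9), apply what we have just shown with a smaller $\varepsilon'$ in place of $\varepsilon$, and with $\delta\le\varepsilon'$. Put $y=y_{\kappa_0}\circ\Phi$, which is a bounded function.

Since $\nu^{-1}(D)\le E\le\varrho$, closeness and (6) show that $E-g(y)$ and $D-\nu(g(y))$ are $O(\varepsilon')$ in $L^1$. By (33),
$$\iint\beta_y(f)\,d\xi\,dV_\gamma=\int\Big(e^{-y}\big(E-g(y)\big)+\nu(g(y))-D\Big)dV_\gamma\le C\varepsilon'.$$

The set $\{f_y>0\}$ has bounded measure in phase space, and $\langle\xi\rangle$ is bounded on it. The function $\chi$ is strictly concave on $[0,\varphi(1)]$. So for each $\vartheta>0$ we have $(f_y-f)_+\le\vartheta+C_\vartheta\beta_y(f)$ on this set. Hence
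$$\iint\langle\xi\rangle|f-f_y|=2\iint\langle\xi\rangle(f_y-f)_++\int(E-g(y))\le C\vartheta+C_\vartheta\varepsilon'.$$
Choosing first $\vartheta$ and then $\varepsilon'$ proves (9). ∎
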